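\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\cof}{\operatorname{cof}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tri}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\hY}{\hat Y}
\newcommand{\tv}{\tilde v}
\newcommand{\zz}{\mathfrak z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cQ}{\mathcal Q}

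\begin{document}

\title[Continuation through a splash singularity]{Continuation through a splash singularity for the free boundary incompressible viscous MHD and Navier--Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that solutions of the two-dimensional free boundary incompressible viscous magnetohydrodynamics (MHD) equations, and in particular of the Navier--Stokes equations, can be continued through every nondegenerate splash singularity. No smallness or symmetry is assumed. The colliding parts of the fluid merge along an arc whose length grows like the square root of time. The topology of the fluid changes, and the new free surface has two moving cusps. The equations hold across the arc, and the energy equality is preserved. If the magnetic fields of the two parts differ at the point of impact, the arc is a current sheet. The proof rests on a self-similar solution of the unsteady Stokes system, a rigidity theorem for it, and scale-invariant estimates in cusped domains.
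\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper is about what happens after a splash singularity of the two-dimensional incompressible viscous MHD equations without magnetic diffusivity. A plasma of unit density and viscosity fills a bounded region $\Omega(t)\subset\R^2$, whose boundary moves with the plasma. The velocity $u=(u^1,u^2)$, the magnetic field $H$ and the total pressure $p$ satisfy
\begin{equation}\label{mhd}
\begin{cases}
\partial_tu+u\cdot\nabla u=\dive(\TT(u,p)+H\otimes H),&\text{in }\Omega(t),\\
\partial_tH+u\cdot\nabla H=H\cdot\nabla u,&\text{in }\Omega(t),\\
\dive u=0,\quad\dive H=0,&\text{in }\Omega(t),\\
(\TT(u,p)+H\otimes H)n=0,&\text{on }\partial\Omega(t).
\end{cases}
\end{equation}
Here $\TT(u,p)=-pI+2Du$, $Du$ is the symmetric part of $\nabla u$, and $n$ is the outer normal. For $H=0$ this is the free boundary Navier--Stokes system without surface tension.

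Hao and Yang \cite{HY} showed that a smooth solution of \eqref{mhd} can end in a splash, that is, its boundary can touch itself in finite time. We put the splash at time $0$ and at the origin of the $(x,y)$-plane. The domain at this time is described by a compact smooth surface $M$ with boundary, possibly disconnected, and a $C^2$ immersion $X_0:M\to\R^2$. We call $(X_0,u_0,H_0)$ a \emph{nondegenerate splash} if the following conditions hold.
\begin{enumerate}[(S1)]
\item $X_0$ is injective, except that $X_0(P_+)=X_0(P_-)=0$ for two points $P_\pm\in\partial M$. Neighborhoods of $P_\pm$, called the two \emph{sheets}, are mapped onto neighborhoods of $0$ in $\{\pm(y-\eta^0_\pm(x))\ge0\}$, where $\eta_\pm^0(0)=\partial_x\eta^0_\pm(0)=0$.
\item $u_0,H_0\in C^1(M)$ are divergence free as fields on $X_0(M\setminus\partial M)$, and $H_0$ is tangent to the boundary near $P_\pm$.
\item The relative curvature and the impact speed are positive:
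\[
\kappa:=\partial_x^2(\eta^0_+-\eta^0_-)(0)>0,\qquad V:=u_0^2(P_-)-u_0^2(P_+)>0.
\]
\end{enumerate}
The ratio $V/\kappa$ is the Reynolds number of the impact. It is arbitrary, and so is the relative tangential velocity of the sheets.

Our main result is the following.

\begin{theorem}\label{main}
For every nondegenerate splash there exist $T>0$, a map $X\in C^1(M\times(0,T])$ and fields $(u,p,H)$ on $\Omega(t):=\operatorname{int}X(M,t)$ with these properties.
\begin{enumerate}[(1)]
\item $X(\cdot,t)\to X_0$ in $C^1(M)$ as $t\to0$. Each $X(\cdot,t)$ is an immersion. It is injective, except that two boundary arcs through $P_\pm$ are mapped onto one $C^1$ graph $S(t)$ over an interval $[a_l(t),a_r(t)]$. Apart from its ends, $S(t)$ lies in $\Omega(t)$. The boundary $\partial\Omega(t)$ is $C^1$ except for cusps at the ends of $S(t)$. At horizontal distance $\xi\le\sqrt t$ from a cusp, the width of the vacuum is comparable to $t^{1/4}\xi^{3/2}$.
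\item System \eqref{mhd} holds in $\Omega(t)$. Precisely, $u(t)\in H^1(\Omega(t))$, $\dive u=\dive H=0$ in $\Omega(t)$,
\[
\partial_tX=u\circ X,\qquad H\circ X=\nabla X(\nabla X_0)^{-1}H_0,
\]
and for almost every $t$ both $p$ and $\partial_tu+u\cdot\nabla u$ belong to $L^2(\Omega(t))$, with
\[
\int_{\Omega(t)}(\partial_tu+u\cdot\nabla u)\cdot\varphi+(\TT(u,p)+H\otimes H):\nabla\varphi=0\quad\text{for all }\varphi\in H^1(\Omega(t)).
\]
Moreover $u\circ X\to u_0$ in $L^2(M)$ as $t\to0$, and the quantity
\[
\frac12\int_{\Omega(t)}(|u|^2+|H|^2)+2\int_0^t\!\int_{\Omega(s)}|Du|^2
\]
equals the energy at the splash time.
\item There is $A_*>0$, depending only on $V/\kappa$, such that $2\sqrt t\,\dot a_r\to A_*$ and $2\sqrt t\,\dot a_l\to-A_*$ as $t\to0$. Under parabolic rescaling, the velocity converges to the self-similar solution of Proposition \ref{selfsim}. At distance $\xi\le\sqrt t$ from the nearest cusp, $|\nabla u|\le Ct^{-1/4}\xi^{-1/2}$, and this rate is attained as $\xi\to0$.
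\item $H$ is bounded. Its one-sided limits on $S(t)$ are tangent to $S(t)$ and equal $H_0(P_\pm)+O(\sqrt t)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
A classical solution of \eqref{mhd} that ends in a nondegenerate splash extends past the splash time as a distributional solution satisfying the energy equality. A simply connected fluid becomes doubly connected, and two colliding drops become one. There are $C^\infty$ initial data for which the magnetic field of the extended solution jumps across an interior arc.
\end{corollary}

The theorem asserts existence. We do not prove uniqueness of the continuation, although we prove a rigidity result for its leading-order profile. We do not treat degenerate splashes, surface tension or three dimensions.

Splash singularities were discovered for water waves by Castro, C\'ordoba, Fefferman, Gancedo and G\'omez-Serrano \cite{C13}. Coutand and Shkoller \cite{CS14} extended the result to the three-dimensional Euler equations. The Navier--Stokes case is due to the same two groups \cite{C19,CS19}, and Di Iorio, Marcati and Spirito \cite{DMS} treated viscoelastic fluids. For viscous MHD, the result of \cite{HY} was carried to three dimensions by Hong, Luo and Zhao \cite{HLZ}. More recently, C\'ordoba, Enciso and Hernandez \cite{CEH} obtained splashes for ideal MHD with a vacuum field, and Giga and Gu \cite{GG} for viscous flow with surface tension. In these works the physical solution stops at the contact. When the proofs follow it further, they do so on an immersed domain whose sheets pass through each other.

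Generalized solutions of two-phase problems, such as those of Abels \cite{Ab}, are measure-valued or varifold solutions and do not describe the interface after a contact. Coalescence driven by surface tension has been studied through exact Stokes flows by Hopper \cite{Ho} and through asymptotics by Eggers, Lister and Stone \cite{ELS}. Cusps on viscous free surfaces appear in the Stokes flows of \cite{JM,HR}. To our knowledge, no solution of the free boundary Navier--Stokes or MHD equations with a sharp, controlled interface had been constructed through a splash.

Several ideas come from the theory of impact and contact. The square-root law goes back to Wagner's inviscid theory \cite{Wa}; see \cite{HOW}, and \cite{PLA} for the self-similarity of early drop impact. Korobkin \cite{Ko} integrated the inviscid problem in time to obtain a variational inequality, and our identity \eqref{compare} is a viscous version of that device. Self-similar growth of an adhesive contact was studied in elasticity by Spence \cite{Sp}.

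The proof proceeds as follows.
\begin{itemize}
\item The contact arc and the viscous layer both have size $\sqrt t$. At this scale the sheets are nearly flat, and the model problem is the unsteady Stokes system in two half-planes joined along a growing segment.
\item For prescribed motions of the sheets and of the ends of the arc, we glue the sheets and solve a linear system. The velocity has a square-root singularity at each end. The ends move faster than the particles, so $\nabla u$ is integrable along every trajectory and the flow map stays $C^1$.
\item The sheets must meet tangentially at the ends of the arc. This is an Abel equation, which we invert to get a law for the speed of the ends.
\item The model problem has a self-similar solution for every Reynolds number. We need its contact force and closing speed to be positive, and the Stokes system has no maximum principle. We obtain these signs by showing that the contact force is an invariant density of a Markov operator.
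\item The signs make the self-similar solution rigid. We solve the nonlinear problem with a small time delay, and a blow-up argument based on rigidity keeps the approximations under control as the delay tends to zero.
\end{itemize}

Section \ref{s2} introduces the norms and Section \ref{s3} the coordinate transformations. The linear system is solved in Section \ref{s4}, and the law for the ends of the arc is derived in Section \ref{s5}. Section \ref{s6} treats the model problem. Section \ref{s7} proves the main results. The appendix collects the facts we use about the stationary Stokes system.

\section{Function spaces}\label{s2}

Fix a finite smooth atlas of $M$ by discs and half-discs. The charts at $P_\pm$ are half-discs $\{\pm\alpha_2\ge0\}$ in which $X_0(\alpha)=\alpha+O(|\alpha|^2)$. Points of $M$ are called labels. Distances and balls are taken in $M$, so they do not mix the sheets. We write $\|\cdot\|_q$ for the $L^q$ norm, and $\chi$ for a smooth cutoff with values in $[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$.

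Given $t_0>0$, put $\eps=\sqrt{t_0}$. Divide labels and positions by $\eps$ and time by $\eps^2$, keep $u$ and $H$, and multiply $p$ by $\eps$. A statement made \emph{at unit scale} is asserted for every $t_0$ in the time interval considered, in these variables, and for $t\in[\frac12,1]$. At unit scale $M$ has diameter $O(1/\eps)$, the functions $\nabla^2X_0,\nabla u_0,\nabla H_0$ are $O(\eps)$, and the magnetic stress is $\eps H\otimes H$.

A \emph{triple} on $(0,T']$ consists of an interval $I(t)=[a_l(t),a_r(t)]$ and two maps $Y,G:M\times(0,T']\to\R^2$. They are candidates for the projection of the contact arc, the flow map and the Lagrangian magnetic field. Let $\Sigma(t)$ be the set of labels in $\partial M$ near $P_\pm$ with $Y^1(\alpha,t)\in I(t)$. It consists of two arcs, whose ends are the \emph{tip labels}. At unit scale, put
\[
r(\alpha,t)=\min\{1,\operatorname{dist}(\alpha,\text{tip labels})\},\qquad d(\alpha,t)=\min\{1,\operatorname{dist}(\alpha,\Sigma(t))\},
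\]
\[
\tri f=\|f\|_{C^{2/5}(M\times[\frac12,1])}+\sup_{\alpha,t}\,d^{1/5}\,\|\nabla_{\alpha,t}f(\cdot,t)\|_{L^5(B(\alpha,d/4))}.
\]

\begin{definition}
Let $A>0$ and $0<\delta\le\frac12$. A triple is \emph{admissible} if
\begin{equation}\label{front}
\dot a_r=\frac{A}{2\sqrt t}(1+e_r),\qquad\dot a_l=-\frac A{2\sqrt t}(1+e_l),\qquad a_l(0)=a_r(0)=0,
\end{equation}
and if at unit scale $\|e_j\|_{C^{1/12}[\frac12,1]}\le\delta$ for $j=l,r$, and
\begin{equation}\label{adm}
\|Y-X_0\|_{C^{1,2/5}(M\times[\frac12,1])}+\tri{\nabla(Y-X_0)}+\tri{G-H_0}\le\eps^{3/4}.
\end{equation}
\end{definition}

We always take $T'\le T$, where $T$ is small and will be decreased finitely many times. The constants in $\lesssim$ depend on the splash and, locally uniformly, on $A$. They do not depend on $t_0$, $\delta$, $T'$ or the triple.

At unit scale the tip labels of an admissible triple move outward with speed comparable to $1$. Hence $\Sigma(t)$ increases, and for every label
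\begin{equation}\label{transv}
\int_t^{t'}r(\alpha,s)^{-\mu}\,ds\lesssim(t'-t)^{1-\mu},\qquad0\le\mu<1.
\end{equation}
By Morrey's inequality, $[\nabla Y]_{C^{3/5}(B(\alpha,d/4))}\lesssim d^{-1/5}$.

\section{Coordinate transformations}\label{s3}

Near the origin, the boundary curves of $Y(M,t)$ are graphs $y=\eta_\pm(x,t)$. The gap $h=\eta_+-\eta_-$ need not vanish on $I(t)$, so we first correct $Y$.

\begin{lemma}\label{glue}
To each admissible triple one can associate a map $\hY$ with $\hY^1=Y^1$, which satisfies \eqref{adm} up to a constant factor and whose gap vanishes on $I(t)$. The map $\hY(\cdot,t)$ depends only on the triple at times $\le t$. It equals $Y(\cdot,t)$ if $h(\cdot,t)=0$ on $I(t)$.
\end{lemma}

\begin{proof}
We use Stein's extension \cite[Chapter VI]{St} with a regularized distance that depends only on the past. For $x>a_r(t)$ let
\[
\varrho(x,t)^{-1}=t^{-3/2}\int_0^t(t-s)^2(x-a_r(s))^{-4}\,ds .
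\]
At unit scale, with $\xi=x-a_r(t)\le1$, we have $x-a_r(s)\approx\xi+t-s$. So $\varrho\approx\xi$ and $|\nabla_{x,t}^k\varrho|\lesssim\xi^{1-k}$ for $k=1,2$.

Take $C_0$ with $C_0\varrho\ge\xi$, and $\phi\in C_c^\infty(C_0,2C_0)$ with $\int\phi=1$ and $\int s\phi=0$. Define $\mathcal D=h$ on $I(t)$ and
\[
\mathcal D(x,t)=\chi(C_1\varrho/\sqrt t)\int h(x-\varrho s,t)\phi(s)\,ds\quad\text{for }x>a_r(t),
\]
with $C_1$ so large that only values of $h$ on $I(t)$ occur. Do the same on the left. The integral reproduces affine functions of $(x,t)$. Subtracting a first-order Taylor polynomial of $h$ gives $\|\mathcal D\|_{C^{1,2/5}}\lesssim\eps^{3/4}$, and $|\partial_x\nabla_{x,t}\mathcal D|\lesssim\eps^{3/4}\xi^{-3/5}$ outside $I(t)$.

With a standard mollifier $\phi_0$, set
\[
\hY=Y-\Big(0,\ \chi(\alpha_2/\sqrt t)\int\mathcal D(Y^1+\alpha_2s,t)\phi_0(s)\,ds\Big)
\]
on the upper sheet, and $\hY=Y$ elsewhere. As a function of $(Y^1,\alpha_2,t)$, the correction is $O(\eps^{3/4})$ in $C^{1,2/5}$. Its second derivatives with at most one $\partial_t$ are $O(\eps^{3/4}d^{-3/5})$. This follows from the H\"older bound for $\mathcal D$ where $\alpha_2\gtrsim d$, and from the second derivative bound elsewhere. Thus \eqref{adm} is preserved up to a constant.
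\end{proof}

Until Section \ref{s7}, $\Omega(t)$ is the flat surface obtained from $M$, immersed by $\hY(\cdot,t)$, by identifying the labels of $\Sigma(t)$ with the same abscissa. It may overlap itself in the plane. We call the glued arc the \emph{seam}, its ends the \emph{tips}, and the boundary curves leaving the tips the \emph{faces}. Functions on $\Omega(t)$ are also regarded as functions on $M$. On $\Omega(t)$ define
\[
H=G\circ\hY^{-1},\qquad b=\partial_t\hY\circ\hY^{-1},\qquad\rho=\frac{\det\nabla X_0}{\det\nabla\hY}\circ\hY^{-1}.
\]
Near the origin, the curves $\alpha_2=\text{const}$ are mapped to graphs $y=Z(x,\alpha_2,t)$, and $Z$ has the regularity of $\hY$.

The next lemma compares nearby times. A tilde denotes composition with $\Phi_t$.

\begin{lemma}\label{Phi}
At unit scale, for $t=1-s$ with $s$ small, there are bi-Lipschitz maps $\Phi_t:\Omega(1)\to\Omega(t)$ with $\Phi_1=\id$. They send tips to tips and equal the identity at distance $\ge2$ from $\partial M$. They satisfy $|\partial_t\Phi_t|\lesssim1$ and
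\begin{gather}
|\nabla\Phi_t-I|+|\tilde b(t)-b(1)|+|\tilde\rho(t)-\rho(1)|\lesssim s^{2/5},\label{P1}\\
|\partial_t\Phi_t-\partial_t\Phi_1|\lesssim s^{2/5}+s^{1/12}\mathbf 1_{\{r\le C\sqrt s\}},\label{P2}\\
\|r^{-1/2}(\nabla\Phi_t-I)\|_2+\eps\|\tilde H(t)-H(1)\|_2\lesssim s^{5/6}.\label{P3}
\end{gather}
\end{lemma}

\begin{proof}
Let $r_j=|(x-a_j(1),\alpha_2)|$. Near the origin put
\[
\Phi_t\big(x,Z(x,\alpha_2,1)\big)=\big(x+m,Z(x+m,\alpha_2,t)\big),
\]
\begin{align*}
m={}&\sum_{j=l,r}\Big\{-s\dot a_j(1)\chi(r_j/c_0)+\big(a_j(t)-a_j(1)+s\dot a_j(1)\big)\chi(r_j/\sqrt s)\Big\}\\
&+\big(1-\chi(|\alpha|/C_2)\big)\big(Y^1(\alpha,t)-Y^1(\alpha,1)\big),
\end{align*}
with $c_0$ small and $C_2$ large. On the seam, $m$ is the same for both sheets, so $\Phi_t$ respects the gluing. For $|\alpha|\ge C_2$ the formula gives $\hY(t)\circ\hY(1)^{-1}$, and we use this map on the rest of $M$. Finally, multiply $\Phi_t-\id$ by a cutoff equal to $1$ within distance $1$ of $\partial M$ and to $0$ beyond distance $2$.

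The second term in braces is $O(s^{13/12})$ and is supported in $r\lesssim\sqrt s$. Its gradient is $O(s^{7/12})$ and its time derivative is $O(s^{1/12})$. Together with \eqref{adm} this gives \eqref{P1} and \eqref{P2}. Its contribution to \eqref{P3} is $s^{7/12}s^{1/4}=s^{5/6}$.

The remaining contributions to \eqref{P3} are terms of size $s$ and increments of $\nabla\hY$, $\nabla Z$ and $G$ along paths of length $O(s)$ in $(\alpha,t)$. These increments are $O(s^{2/5})$ where $d\le Cs$. On the other balls $B(\alpha,d/8)$ their $L^2$ means are $O(sd^{-3/5})$. On a bounded region the weighted $L^2$ norm is therefore $O(s^{9/10}|\log s|^{1/2})$. Farther out the $L^2$ means on unit balls are $O(\eps^{3/4}s)$. This suffices, since $\nabla\Phi_t-I$ is supported in a set of area $O(\eps^{-1})$ and $M$ has area $O(\eps^{-2})$.
\end{proof}

\begin{remark}\label{smoothchart}
Suppose that the triple is smooth, and replace the braces by $(a_j(t)-a_j(1))\chi(r_j/c_0)$. Near each tip this is a translation following the tip. The resulting maps are smooth in $t$ with values in Lipschitz maps, and $\tilde\rho,\tilde b,\tilde H$ are smooth in $t$ with values in $L^\infty$.
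\end{remark}

\section{Local existence and estimates for the linear system}\label{s4}

For a given admissible triple we seek $(u,p)$ with $u(t)\in H^1(\Omega(t))$, $\dive u=0$ and
\begin{equation}\label{lin}
\int_{\Omega(t)}F\cdot\varphi+(\TT(u,p)+H\otimes H):\nabla\varphi=0\quad\text{for all }\varphi\in H^1(\Omega(t)),
\end{equation}
where $F=\rho(\partial_tu+b\cdot\nabla u)$. We put $v=u\circ\hY$, so that $F=\rho\,\partial_tv$, and require $v(t)\to u_0$ in $L^2(M)$ as $t\to0$. Let $u_\pm(x,t)$ be the traces of $u$ on the two sheets, and $[u]=u_+-u_-$.

Extend $u_0$ to a collar of the immersed surface as a $C^1$ divergence-free field. Write $u_0=\nabla^\perp\psi_\pm$ on the sheets, with $\psi_\pm(0)=0$. For a large constant $C$, the field
\[
\bar u=u_0-\nabla^\perp\big(\chi(|(x,y)|/C\sqrt t)\,\psi_\pm\big)
\]
vanishes near the seam, and $\|\nabla\bar u\|_2+\sqrt t\,\|\partial_t\bar u\|_2\lesssim1$.

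\begin{proposition}\label{linear}
For a smooth admissible triple, \eqref{lin} has a unique solution. At unit scale,
\begin{gather}
\|u-\bar u\|_2+\|\nabla u\|_2+\|F\|_2+\|r^{1/5}F\|_5+\|v\|_{C^{2/5}(M\times[\frac12,1])}\lesssim1,\label{E0}\\
|\nabla v|\lesssim r^{-1/2},\qquad[\nabla v]_{C^{2/5}(B(\alpha,r/4))}\lesssim r^{-9/10},\label{E1}\\
\|\nabla^2v\|_{L^5(B(\alpha,d/4))}\lesssim r^{-9/10}d^{-1/5},\qquad\|\nabla^2v\|_{L^5(\{d\ge1/2\})}\lesssim1,\label{E2}
\end{gather}
and $|p|\lesssim r^{-1/2}$ within bounded distance of $\partial M$. At the right tip there is $k(t)\in\R^2$ with $\|k\|_{C^{1/10}[\frac12,1]}\lesssim1$ such that, for $0<\xi\le c_0$,
\begin{equation}\label{E3}
\begin{gathered}
u_\pm(a_r+\xi,t)=u_\pm(a_r,t)\pm\tfrac12k\sqrt\xi+R_\pm(\xi,t),\\
|R_\pm|\lesssim\xi^{4/5},\qquad|\partial_\xi R_\pm|\lesssim\xi^{-1/5},\qquad[\partial_\xi R_\pm]_{C^{3/5}[\xi/2,\xi]}\lesssim\xi^{-4/5}.
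\end{gathered}
\end{equation}
The analogous expansion holds at the left tip.
\end{proposition}

\begin{proof}
\textbf{Step 1. Existence and energy.}
Pull back by the maps of Remark \ref{smoothchart}. The constraint becomes $\cof\nabla\Phi:\nabla\tv=0$, where $\tv=u\circ\Phi$. With $\mathsf B$ from Lemma \ref{Bog}, the map
\[
\tv\mapsto\tv+\mathsf B\big(\cof(\nabla\Phi-I):\nabla\tv\big)
\]
turns this constraint into the usual one. It is smooth in $t$ and close to the identity on $H^1$. The same is true on $L^2$, because the argument of $\mathsf B$ equals $\dive(\cof(\nabla\Phi-I)^\top\tv)$. So \eqref{lin} becomes a linear parabolic problem in fixed spaces with smooth coefficients. Lions's theorem \cite{LM} gives a solution from any initial time $t'>0$, with initial value $\bar u(t')$. It is smooth in $t>t'$ with values in $H^1$, and $\mathsf B$ yields the pressure.

Korn's inequality holds uniformly on the images of $M$. Testing with $w=u-\bar u$, in the original variables, we get
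\[
\frac12\frac d{dt}\int\rho|w|^2+2\|Dw\|_2^2\lesssim t^{-1/2}\|w\|_2+\|Dw\|_2 .
\]
Hence $\|w\|_2^2+\int_{t'}^t\|\nabla w\|_2^2\lesssim t$, and we may let $t'\to0$. The energy identity also gives uniqueness. At unit scale, $\|u-\bar u\|_2\lesssim1$.

\textbf{Step 2. Estimates at a fixed time.}
Work at unit scale and put
\[
N(t)=1+\|F\|_2+\|r^{1/5}F\|_5 .
\]
Testing with $u-\bar u$ gives
\begin{equation}\label{half}
\|\nabla u\|_2\lesssim N^{1/2}.
\end{equation}
We claim that \eqref{E1}--\eqref{E3}, the pressure bound and the bounds $|u|+|k|\lesssim1$ hold with an extra factor $N$.

On a unit cell at the boundary, testing with a local right inverse of the divergence bounds $p$ in $L^2$ by the local norms of $\nabla u$, $F$ and $\eps H\otimes H$. Away from the tips the claim then follows from Lemma \ref{local}. For the second bound in \eqref{E2}, sum the fifth powers of the local estimates. The magnetic field contributes $O(\eps)$ on each of $O(\eps^{-2})$ cells.

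Near the right tip, use the chart $(\xi,\alpha_2)\mapsto(a_r+\xi,Z(a_r+\xi,\alpha_2,t))$. Precompose it on each half-plane with a linear map, so that its gradient at the tip is the same rotation on both sides. The two linear maps agree on the axis. After rotating $u$ we are in the setting of Lemma \ref{corner}, with
\[
\|f\|_2\lesssim N,\qquad|\Gamma|+|g|\lesssim1+r^{2/5}(|\nabla u|+|p|).
\]
Apply that lemma with $\mu=2/5$ and then with $\mu=4/5$. This writes $(u,p)$ as a constant velocity, plus a singular pair, plus a remainder $(u^\flat,p^\flat)$. The $L^2$ mean of $(\nabla u^\flat,p^\flat)$ at distance $r$ from the tip is $O(Nr^{-1/5})$.

The remainder solves the Stokes system with the force $F$ and with stress and divergence data of size $Nr^{-1/10}$. These data are measured in the dilation-invariant $W^{1,5}$ norm near the faces, and in the piecewise $C^{2/5}$ norm elsewhere. Lemma \ref{local} on balls of radius comparable to $r$ now gives \eqref{E1}, \eqref{E3} and the pressure bound. It also gives \eqref{E2} where $d\approx r$. Where $d\ll r$, subtract from $u$ its affine Taylor polynomial and use the interior estimate:
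\[
\|\nabla^2u\|_{L^5(B(\alpha,d/4))}\lesssim d^{-3/5}\cdot Nd^{2/5}r^{-9/10}+Nr^{-1/5}+d^{-1/5}.
\]
The chain rule and \eqref{adm} transfer these bounds to $v$. This proves the claim.

The function $N$ is locally bounded for $t>0$. Indeed, by Step 1, $|F|$ is bounded by $C|\nabla u|$ plus a function in $L^2\cap L^5$. The argument above, using only $F\in L^2$ and the last sentence of Lemma \ref{local}, gives $r^{1/5}\nabla u\in L^5$.

\textbf{Step 3. The bound for $N$.}
Let $s_0$ be small, $N^*=\sup_{[1-s_0,1]}N$ and $t=1-s$ with $s\le s_0$. Now let $\Phi$ be the map of Lemma \ref{Phi}, $\tv=u\circ\Phi$, $J=\det\nabla\Phi$ and $\rho_1=\rho(1)$. Let $\mathcal V$ be the space of divergence-free fields in $H^1(\Omega(1))$. For $\varphi\in\mathcal V$,
\begin{equation}\label{frozen}
\int\rho_1\partial_t\tv\cdot\varphi+2D\tv:D\varphi=\int f\cdot\varphi+\Gamma:\nabla\varphi,
\end{equation}
where
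\begin{align*}
f&=(\rho_1-J\tilde\rho)\partial_t\tv-J\tilde\rho\,\nabla\tv\,(\nabla\Phi)^{-1}(\tilde b-\partial_t\Phi),\\
\Gamma&=\TT(\tv,\tilde p)-\big((\TT(u,p)+\eps H\otimes H)\circ\Phi\big)\cof\nabla\Phi .
\end{align*}
By Step 2 and \eqref{P3},
\[
\|\partial_t\tv\|_2+\|f\|_2\lesssim N^*,\qquad\|\Gamma(t)-\Gamma(1)\|_2\lesssim N^*s^{5/6}.
\]
By the Piola identity,
\[
\dive\tv=-\cof(\nabla\Phi-I):\nabla\tv=\dive R,\qquad R=-(\cof\nabla\tv)^\top(\Phi-\id).
\]
So $\zz=\mathsf B\dive\tv$ satisfies
\begin{equation}\label{z1}
\|\zz\|_{H^1}\lesssim N^*s^{5/6},\qquad\|\zz\|_2\lesssim(N^*)^{1/2}s .
\end{equation}

The field $w=\tv(t)-\tv(1)-\zz$ lies in $\mathcal V$, and $\|w\|_2\lesssim N^*s$. Subtract \eqref{frozen} at times $t$ and $1$ and test with $w$. This gives $\|\nabla\tv(t)-\nabla\tv(1)\|_2\lesssim N^*s^{1/2}$. We also have $\|\nabla\tv\|_{L^2(r\le C\sqrt s)}\lesssim N^*s^{1/4}$. With \eqref{P1} and \eqref{P2} it follows that
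\begin{equation}\label{z2}
\|f(t)-f(1)\|_2\lesssim N^*s^{1/3},\qquad\|\zz+s\zz_1\|_2\lesssim N^*s^{4/3},
\end{equation}
where $\zz_1=-\mathsf B\dive((\cof\nabla u(1))^\top\partial_t\Phi_1)$. By \eqref{half}, $\|\zz_1\|_2\lesssim(N^*)^{1/2}$.

We use the inequality $\|\cdot\|_5\lesssim\|\cdot\|_2^{2/5}\|\cdot\|_{H^1}^{3/5}$. By \eqref{z1} and \eqref{z2}, the values of $\zz/s$ at $s$ and $s/2$ differ by $O(N^*s^{1/30})$ in $L^5$. Summing over dyadic $s\le s_0$ gives
\begin{equation}\label{z3}
\|\zz_1\|_5\lesssim s_0^{1/30}N^*+s_0^{-1}(N^*)^{4/5}.
\end{equation}

Let $\mathcal H$ be the closure of $\mathcal V$ in $L^2(\rho_1)$, and $\cP$ the orthogonal projection onto it. Let $\cA$ be the self-adjoint operator of the form $\int2Dw:D\varphi+\rho_1w\cdot\varphi$ on $\mathcal V$. Put $\zz^\flat=\zz+s\zz_1$ and $w_1=\partial_t\tv(1)-\zz_1$. Then $w_1=-\lim w/s$ belongs to $\mathcal H$. The difference of \eqref{frozen} at times $t$ and $1$ reads
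\begin{gather*}
\partial_t(w+\cP\zz^\flat)+\cA w=w_1+f^\flat+\Gamma^\flat,\\
\|f^\flat\|_{\mathcal H}\lesssim N^*s^{1/3},\qquad\|\Gamma^\flat\|_{\mathcal V'}\lesssim N^*s^{5/6}.
\end{gather*}
Since $w+\cP\zz^\flat$ vanishes at $t=1$, Duhamel's formula on $[1-s_0,1]$ yields
\[
w_1=e^{-s_0\cA}\big(w_1-\cA(w+\cP\zz^\flat)(1-s_0)\big)-\int_0^{s_0}\cA e^{-s\cA}\big(f^\flat+\Gamma^\flat+\cA\cP\zz^\flat\big)(1-s)\,ds .
\]
The integrand is $O(N^*s^{-2/3})$ in $\mathcal H$ and $O(N^*s^{-7/6})$ in $\mathcal V$. So it is $O(N^*s^{-29/30})$ in $L^5$. Equation \eqref{frozen} at $t=1$ and \eqref{half} give $\|w_1\|_{\mathcal V'}\lesssim(N^*)^{1/2}$. Step 1 and \eqref{z1} give $\|w\|_2+\|\zz^\flat\|_2\lesssim(N^*)^{1/2}$. Therefore
\[
\|w_1\|_2+\|w_1\|_5\lesssim s_0^{1/30}N^*+s_0^{-2}(N^*)^{1/2}.
\]

Finally $F(1)=\rho_1(w_1+\zz_1)-f(1)$ with $|f(1)|\lesssim|\nabla u|$, and
\[
\|r^{1/5}\nabla u\|_5\le\|r^{1/5}\nabla u\|_6^{9/10}\|\nabla u\|_2^{1/10}\lesssim N^{19/20}.
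\]
Combining these bounds with \eqref{z3} and Young's inequality, we get
\[
N(1)\le Cs_0^{1/30}N^*+Cs_0^{-\nu}
\]
for a fixed $\nu$. This holds at every scale.

Given $t_0$, put $s_j=2^{-j}s_*$ and $t_{j+1}=(1-s_j)t_j$. Let $N_j$ be the supremum over $[t_j,t_0]$ of the scale-invariant version of $N$. Then $N_j\le Cs_j^{1/30}N_{j+1}+Cs_j^{-\nu}$. The $N_j$ are bounded, since $t_j\ge t_0/2$. If $Cs_*^{1/30}\le2^{-\nu-1}$, iteration gives $N_0\lesssim1$.

\textbf{Step 4. Regularity in time.}
By \eqref{E1}, $v$ is $C^{1/2}$ in $\alpha$. The mean of $|\partial_tv|$ on a ball of radius $\lambda\le1$ is $O(\lambda^{-3/5})$. So $|v(t)-v(t')|\lesssim\lambda^{1/2}+|t-t'|\lambda^{-3/5}$, which gives the exponent $5/11>2/5$. Next, $[u](a_r(t)+\xi,t)$ is $C^{2/5}$ in $t$, uniformly in $\xi$. By \eqref{E3},
\[
|k(t)-k(t')|\lesssim|t-t'|^{2/5}\xi^{-1/2}+\xi^{3/10}.
\]
Taking $\xi=c_0|t-t'|^{1/2}$ gives the exponent $3/20>1/10$.
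\end{proof}

\section{The flow map and the motion of the tips}\label{s5}

Let $v$ be given by Proposition \ref{linear}. We first show that its flow satisfies \eqref{adm} with room to spare.

\begin{lemma}\label{flow}
Let $\theta>0$ and $X=X_0+\int_0^t(1-\chi(s/2\theta))v\,ds$. At unit scale, uniformly in $\theta$,
\[
\|X-X_0\|_{C^{1,2/5}}+\tri{\nabla(X-X_0)}+\tri{\nabla X(\nabla X_0)^{-1}H_0-H_0}\lesssim\eps .
\]
\end{lemma}

\begin{proof}
At unit scale $\partial_tX$ is $\eps v$ times the cutoff. So the bounds for $\partial_tX$ and $\partial_t\nabla X$ follow from \eqref{E0} and \eqref{E1}. By \eqref{E1},
\[
|\nabla v(\alpha)-\nabla v(\alpha')|\lesssim|\alpha-\alpha'|^{2/5}\big(r(\alpha)^{-9/10}+r(\alpha')^{-9/10}\big).
\]
Integrate this, \eqref{E1} and \eqref{E2} over $s\in[t/2,t]$. Using \eqref{transv} and $d(\alpha,s)\ge d(\alpha,t)$, we obtain the required bounds for this part of the integral. The H\"older bound for $\nabla X$ in time also follows from \eqref{transv}.

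An earlier dyadic interval has a length scale $\lambda<1$. By scaling, it contributes $O(\eps\lambda^{3/5})$ to the $C^{2/5}$ norm of $\nabla X$. It contributes
\[
O\big(\eps\lambda^{2/5}\min\{1,d/\lambda\}^{-1/5}\big)=O(\eps\lambda^{2/5}d^{-1/5})
\]
to $\|\nabla^2X\|_{L^5(B(\alpha,d/4))}$, where for $d\ge\lambda$ we use the second bound in \eqref{E2}. These contributions are summable. The last norm is controlled by the second one, because $(\nabla X_0)^{-1}H_0\in C^1$.
\end{proof}

We now derive the law for the right tip. The left tip is treated by reflecting $x$. Write $a=a_r$, and let $\alpha_\pm(t)$ be the right tip labels. A prime denotes $\partial_{\alpha_1}$ along $\partial M$. On the two sheets define
\[
\vartheta_\pm=\arg X_0',\qquad\omega_\pm=\frac{Y'\times v'}{|Y'|^2}.
\]
If $\partial_tY=v$, then $\omega_\pm=\partial_t\arg Y'$. In that case the sheets are tangent at the tip exactly when
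\begin{equation}\label{tangent}
\vartheta_+(\alpha_+(t))-\vartheta_-(\alpha_-(t))+\int_0^t\big(\omega_+(\alpha_+(t),s)-\omega_-(\alpha_-(t),s)\big)\,ds=0 .
\end{equation}

To solve this equation for $\dot a$, we separate the singular part of the integrand. Evaluating $Y$ at $(\alpha_\pm(t),t)$, put
\[
b_\pm=\partial_tY^1,\qquad\ell_\pm=a-\int_0^tb_\pm,\qquad K_\pm=-\frac{(Y^1)'\,(Y'\times k)}{2|Y'|^2}.
\]
Let $\bar b$, $\ell$ and $K$ be the averages of these over the two signs. Define
\begin{align*}
\Theta(t)={}&\vartheta_+(\alpha_+(t))-\vartheta_-(\alpha_-(t))\\
&+\sum_\pm\int_0^t\Big(\pm\omega_\pm(\alpha_\pm(t),s)+\frac{K_\pm(s)}{2\sqrt{\ell_\pm(t)-\ell_\pm(s)}}\Big)ds,\\
c(t)={}&\frac1\pi\Big(\frac{\Theta(t)}{\sqrt{\ell(t)}}+\frac12\int_0^t\frac{\Theta(t)-\Theta(s)}{(\ell(t)-\ell(s))^{3/2}}\,\dot\ell(s)\,ds\Big).
\end{align*}
In passing to unit scale, $\Theta$ is divided by $\eps$, $c$ is divided by $\eps^{1/2}$, and $K$ is multiplied by $\eps^{1/2}$.

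\begin{lemma}\label{abel}
At unit scale, $\|\Theta\|_{C^{3/5}}+\|c\|_{C^{1/10}}+\|K\|_{C^{1/10}}\lesssim1$ and $\|b_\pm\|_{C^{2/5}}\lesssim\eps^{3/4}$. If $b_+=b_-$, then \eqref{tangent} holds for all $t\le T'$ if and only if $c\,\dot\ell=K$ on $(0,T']$.
\end{lemma}

\begin{proof}
The bounds for $K$ and $b_\pm$ follow from Proposition \ref{linear} and \eqref{adm}. The terms $\vartheta_\pm$ are Lipschitz and vanish at $P_\pm$. Let $\Xi(t,s)$ be either integrand in $\Theta$. We claim that for $\frac14\le s<t<t'\le1$,
\begin{equation}\label{Xi}
|\Xi(t,s)|\lesssim(t-s)^{-1/5},\qquad|\Xi(t',s)-\Xi(t,s)|\lesssim(t'-t)^{3/5}(t-s)^{-4/5}.
\end{equation}
If $t-s$ is not small, this follows from \eqref{E1}, \eqref{E2} and Morrey's inequality. Otherwise put $\xi=Y^1(\alpha_\pm(t),s)-a(s)$. By \eqref{E3} and the $C^{2/5}$ and $C^{3/5}$ bounds for $Y'$,
\[
\pm\omega_\pm(\alpha_\pm(t),s)=-\tfrac12K_\pm(s)\,\xi^{-1/2}
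\]
up to an error satisfying \eqref{Xi}. Moreover $\xi=0$ at $t=s$, and
\[
\partial_t\xi=(Y^1)'(\alpha_\pm(t),s)\,\dot\alpha_\pm(t)=\dot\ell_\pm(t)\big(1+O((t-s)^{2/5})\big).
\]
So $\xi^{-1/2}-(\ell_\pm(t)-\ell_\pm(s))^{-1/2}$ is $O((t-s)^{-1/10})$, and its $t$-derivative is $O((t-s)^{-11/10})$. This proves \eqref{Xi}.

For $s<\frac14$ and $t\ge\frac12$, the label $\alpha_\pm(t)$ is at distance $\gtrsim1$ from $\Sigma(s)$. The estimates at the scale of $s$ give $|\Xi|\lesssim s^{-1/2}$ and a $C^{3/5}$ seminorm $O(s^{-4/5})$ in $t$. Integration in $s$ proves the bound for $\Theta$.

This bound holds at all scales. So $\Theta$, as a function of $\ell\in[0,\ell(1)]$, is $C^{3/5}$ and vanishes at $0$. The function $\sqrt\pi\,c$ is its Marchaud derivative of order $\frac12$. By the Hardy--Littlewood theorem \cite[\S13]{SKM}, $c\in C^{1/10}$ and
\[
\Theta(t)=\int_0^tc(s)\dot\ell(s)(\ell(t)-\ell(s))^{-1/2}\,ds.
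\]
If $b_+=b_-$, the left side of \eqref{tangent} therefore equals $\int_0^t(c\dot\ell-K)(s)\,(\ell(t)-\ell(s))^{-1/2}ds$. The Abel transform is injective, and the last assertion follows.
\end{proof}

Where $c>0$ we put
\begin{equation}\label{Edef}
E_r=\frac{2\sqrt t}A\Big(\bar b+\frac Kc\Big)-1,
\end{equation}
and define $E_l$ by reflection. The tip laws $c\dot\ell=K$ then read $e=E$, where $e=(e_l,e_r)$ and $E=(E_l,E_r)$. Note that $E(t)$ depends only on the triple at times $\le t$.

\section{The self-similar solution and its rigidity}\label{s6}

Let $I(t)$ satisfy \eqref{front} on $(0,1]$. Let $D(t)$ be the union of the two open half-planes and the open segment $(a_l,a_r)\times\{0\}$. Put $u_\infty=u_0(P_\pm)$ for $\pm y>0$. A \emph{flat solution} satisfies
\[
\partial_tu=\dive\TT(u,p),\quad\dive u=0\ \text{ in }D(t),\qquad\TT(u,p)n=0\ \text{ on the faces},
\]
together with
\[
t^{-1/2}\|u-u_\infty\|_2+\|\nabla u\|_2+t^{1/2}\|\partial_tu\|_2\lesssim1.
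\]
By the energy identity it is determined by $I(t)$. Its \emph{gap} and \emph{contact force} are
\[
h(x,t)=\tfrac12\kappa x^2+\int_0^t[u^2](x,s)\,ds,\qquad P(x,t)=-\TT_{22}(x,0,t).
\]
We define $K$, $c$ and $E$ as before, taking $Y=\id$ and replacing $\vartheta_+-\vartheta_-$ by $\kappa a$. Thus $K=-k^2/2$, where $k^2$ is the second component of $k$.

\begin{lemma}\label{blow}
Consider admissible triples on $(0,t_n]$ with $t_n\to0$, and solutions of \eqref{lin} satisfying the estimates of Proposition \ref{linear}. Pass to unit scale with $t_0=t_n$. Along a subsequence the following holds, locally in $t\in(0,1]$. The tips converge in $C^1$. The velocities $v_n$ converge locally uniformly on each closed half-plane to a flat solution with the same estimates. In $C^{1/12}$, the functions $K_n$ and $c_n$ converge to those of the flat solution, and $\bar b_n\to0$.
\end{lemma}

\begin{proof}
By \eqref{adm}, $\hY_n\to\id$ on each half-plane, $\rho_n\to1$, $b_n\to0$, and the magnetic stress tends to zero. The estimates give the convergence of the tips and of $v_n$, and the locally uniform convergence of $\nabla v_n$ away from the tips. The pressures converge weakly, up to functions of time in the interior.

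The equation passes to the limit away from the tips. It then holds for all test functions, because points have zero $H^1$ capacity. By \eqref{E3}, $k_n$ converges uniformly. Dominated convergence, with \eqref{Xi} and the $C^{3/5}$ bound, gives the convergence of $\Theta_n$ and then of $c_n$. The bounds in $C^{1/10}$ upgrade this to convergence in $C^{1/12}$.
\end{proof}

From now on, flat solutions are limits of this kind. Step 2 of Section \ref{s4} applies to them with the identity chart. At unit scale, for small $\xi>0$ and almost every $t$, it gives
\begin{equation}\label{signs}
[u^2](a_r+\xi)=-2K\sqrt\xi+O(\xi^{4/5}),\qquad P(a_r-\xi)=K\xi^{-1/2}+O(\xi^{-1/5}).
\end{equation}

As in Lemma \ref{flow}, $h$ is $C^1$ for $t>0$, and \eqref{tangent} now says $\partial_xh(a_r(t),t)=0$. Since $[u]=0$ on $I(t)$, we have $\frac d{dt}h(a_r,t)=\dot a_r\,\partial_xh(a_r,t)$. Also $h(x,\cdot)$ is constant once $x\in I(t)$. By Lemma \ref{abel},
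\begin{equation}\label{equiv}
c\dot\ell=K\text{ at both tips for all }t\quad\Longleftrightarrow\quad h=0\text{ on }I(t)\text{ for all }t .
\end{equation}

The quantities $h$, $P$ and $K$ depend only on the part of $u$ that is symmetric under reflection in the $x$-axis. In studying them we may therefore assume that $u_\infty=(0,\mp V/2)$, and that the shear stress vanishes on the axis.

Let $u$ and $u^*$ be two such solutions whose gaps vanish on their contact intervals. Put
\[
\zeta=\int_0^t(u-u^*),\qquad\Pi=\int_0^tP,\qquad\Pi^*=\int_0^tP^*.
\]
For fields $\varphi$ that are $H^1$ and divergence free in each half-plane,
\[
\int\partial_tu\cdot\varphi+2Du:D\varphi=\int P[\varphi^2]\,dx.
\]
Subtract the same equation for $u^*$, integrate in time, and then take $\varphi=\zeta(t)$. Since $[\zeta^2]=h-h^*$ and $\Pi h=\Pi^*h^*=0$, we get
\begin{equation}\label{compare}
\frac12\frac d{dt}\|\zeta\|_2^2+2\|D\zeta\|_2^2=-\int_{I\setminus I^*}\Pi\,h^*\,dx-\int_{I^*\setminus I}\Pi^*h\,dx .
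\end{equation}

\begin{proposition}\label{selfsim}
For each $A>0$ there is a flat solution with $I(t)=[-A\sqrt t,A\sqrt t]$, and it is self-similar. It satisfies $P\ge0$, $K>0$, and $[u^2]<0$ outside $I(t)$. There is exactly one $A=A_*(V/\kappa)$ for which $h=0$ on $I(t)$. For this value, $h>0$ outside $I(t)$, $c>0$ and $E=0$.
\end{proposition}

\begin{proof}
\textbf{Step 1. Existence.}
Apply Lemma \ref{blow} to a smooth admissible triple with $e=0$, for instance the mollification of $(X_0,H_0)$ in Section \ref{s7}. By uniqueness, the limit is invariant under parabolic dilations, so it extends to all $t>0$. Its symmetric part is also symmetric in $x$. Thus
\[
P=t^{-1/2}g(x/\sqrt t),\qquad-[u^2]=U(x/\sqrt t).
\]
Here $g\in L^1$ is even and supported in $[-A,A]$. The function $U$ is even, bounded and continuous. It vanishes on $[-A,A]$, and $U-V\in H^{1/2}(\R)$.

\textbf{Step 2. An equation on the boundary.}
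Let $W=u^2_++V/2$, so that $-[u^2]=V-2W$. Take the Fourier transform in $x$, with variable $\sigma>0$, and the Laplace transform in $t$, with variable $s$. Put $m=\sqrt{s+\sigma^2}$. In the upper half-plane,
\[
u-u_\infty=\nabla(C_1e^{i\sigma x-\sigma y})+\nabla^\perp(C_2e^{i\sigma x-my}),\qquad p=-sC_1e^{i\sigma x-\sigma y}.
\]
Vanishing shear stress gives $C_2=-2i\sigma^2C_1/(s+2\sigma^2)$. Computing $u^2$ and $\TT_{22}$ on the axis, we find
\[
\hat P=\frac{(s+2\sigma^2)^2-4\sigma^3m}{\sigma s}\,\hat W=\sigma\,\Lambda(s/\sigma^2)\,\hat W,\qquad\Lambda(z)=z+\frac{4\sqrt{1+z}}{1+\sqrt{1+z}} .
\]
The function $\Lambda$ is positive on $[0,\infty)$ and maps the upper half-plane into itself. So $1/\Lambda$ is a Stieltjes function \cite[Chapters 6 and 7]{SSV}. It is holomorphic near $0$, with $\Lambda(0)=2$ and $\Lambda(z)\sim z$ at infinity. Hence
\[
\frac2{\Lambda(z)}=\int\frac\lambda{z+\lambda}\,d\mu(\lambda)=1-\int\frac z{z+\lambda}\,d\mu(\lambda),
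\]
where $\mu$ is a probability measure on some $[\lambda_0,\infty)$, $\lambda_0>0$, with finite first moment. It follows that
\[
2|\partial_x|W=P-\int\partial_t\mathcal T_\lambda\,d\mu(\lambda),\qquad(\partial_t-\lambda\partial_x^2)\mathcal T_\lambda=P,\quad\mathcal T_\lambda|_{t=0}=0 .
\]
Write $q_\lambda=\partial_t\mathcal T_\lambda(\cdot,1)$ and $\cQ g=\int q_\lambda\,d\mu$. Then
\begin{equation}\label{bdry}
|\partial_x|U=\cQ g-g .
\end{equation}

\textbf{Step 3. Positivity.}
The operator $\cQ$ is defined for every even integrable $g$ supported in $[-A,A]$. Let $\mathcal T=\mathcal T_\lambda(\cdot,1)$. Self-similarity gives $2q_\lambda=\mathcal T-x\mathcal T_x$, and the heat equation gives $\lambda\mathcal T_{xx}=q_\lambda-g$. Therefore $2\lambda\,\partial_xq_\lambda=x(g-q_\lambda)$, and
\[
q_\lambda(x)=\tfrac12\mathcal T(0)e^{-x^2/4\lambda}+\int_0^{|x|}\frac{x'}{2\lambda}e^{-(x^2-x'^2)/4\lambda}g(x')\,dx' .
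\]
Also $\int q_\lambda=\int\mathcal T=\int g$. So $\cQ$ preserves the integral, and $\cQ g>0$ everywhere whenever $g\ge0$ and $g\ne0$. The function $\cQ g$ is bounded. It has a finite first moment, because that of $q_\lambda$ is $O(1+\sqrt\lambda)$.

Let $\mathcal G$ be the Green function of the plane slit along $[-A,A]$. Let $\varpi_{x'}$ be the density of the harmonic measure of the slit seen from $x'$. Then
\begin{equation}\label{green}
U(x)=\frac1\pi\int_{|x'|>A}\mathcal G(x,x')\,\cQ g(x')\,dx' .
\end{equation}
Indeed, by \eqref{bdry} the even harmonic extensions of the two sides differ by a bounded function that is harmonic off the slit and zero on it. Applying $|\partial_x|$ to \eqref{green} on $(-A,A)$, we obtain
\[
g=\mathcal Mg:=\mathbf 1_{(-A,A)}\cQ g+\int_{|x'|>A}\varpi_{x'}\,\cQ g(x')\,dx' .
\]

The operator $\mathcal M$ preserves the integral, and it maps nonzero nonnegative functions to strictly positive functions on $(-A,A)$. If $g$ changed sign, we would have $|g|<\mathcal M|g|$ almost everywhere on $(-A,A)$, although both sides have the same integral. So $g$ has one sign. If $g\le0$, then $U\le0$ by \eqref{green}, contrary to $U-V\in L^2$. Thus $g\ge0$ and $g\ne0$. Now \eqref{green} gives $U>0$ for $|x|>A$, and $U(A+\xi)\gtrsim\sqrt\xi$ for small $\xi$. By \eqref{signs}, $K>0$.

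\textbf{Step 4. The value of $A$.}
The condition $h(x,x^2/A^2)=0$ is equivalent to
\begin{equation}\label{Astar}
\frac\kappa V=\mathcal I(A):=\frac4V\int_A^\infty U(x)\,x^{-3}\,dx .
\end{equation}
By linearity, $\mathcal I$ does not depend on $V$. It is continuous in $A$, by the locally uniform estimates, compactness and uniqueness.

To find its limits take $V=1$. Use the energy inequality of Section \ref{s4} with
\[
\bar u=u_\infty-\nabla^\perp\big(\phi(|(x,y)|/\sqrt t)\,\psi_\pm\big),
\]
where the $\psi_\pm$ are linear and $\phi=1$ on $[0,A]$. Keeping track of $A$, it gives
\[
\|u(1)-u_\infty\|_2\le\|\bar u(1)-u_\infty\|_2+C\int_0^1\|\partial_t\bar u\|_2\,dt+C\|\nabla\bar u(1)\|_2 .
\]
For large $A$, a cutoff at radius $2A$ makes the right side $O(A)$. For small $A$, a logarithmic cutoff between $A$ and $\sqrt A$ makes it $o(1)$. Pairing $u-u_\infty$ with the gradient of the harmonic extension of a function $\varphi$ gives
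\[
\Big|\int(U-1)\varphi\,dx\Big|\le C\|u(1)-u_\infty\|_2\|\varphi\|_{\dot H^{1/2}}.
\]
Recall that $U\ge0$. The choice $\varphi=(A^2+x^2)^{-3/2}$ gives $\mathcal I(A)\le CA^{-2}$ for large $A$. Choices $0\le\varphi\le x^{-3}$ in $C_c^\infty(0,\infty)$ give $\mathcal I(A)\to\infty$ as $A\to0$. So \eqref{Astar} has a solution $A_*$.

For this value, $h(x,t)=\int_t^{x^2/A_*^2}U(x/\sqrt s)\,ds>0$ outside $I(t)$. If there were two such values, the right side of \eqref{compare} would be nonpositive and the two solutions would coincide. This is impossible, because each is singular exactly at its own tips. Finally \eqref{equiv} gives $c=K/\dot a_r>0$ and $E=0$.
\end{proof}

From now on $A=A_*$. Let $K_*$ and $c_*$ be the values of $K$ and $c$ for the self-similar solution at $t=1$. For $\delta$ and $T$ small enough, every smooth admissible triple satisfies
\begin{equation}\label{lower}
K(1)\ge K_*/2,\qquad c(1)\ge c_*/2\qquad\text{at unit scale, at both tips.}
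\end{equation}
Otherwise we could apply Lemma \ref{blow} to counterexamples with $\delta_n\to0$ and $t_n\to0$. The limit would be the self-similar solution, which is a contradiction. Flat solutions inherit \eqref{lower}. In particular $E$ is defined and is bounded in $C^{1/10}$ at unit scale.

\begin{proposition}\label{rigid}
If $\delta$ is small enough, a flat solution with $e=E$ on $(0,1]$ is the self-similar one. In particular $e=E=0$.
\end{proposition}

\begin{proof}
By \eqref{equiv}, $h=0$ on $I(t)$. By \eqref{signs} and \eqref{lower}, there is $\xi_0>0$, independent of $\delta$, with the following property. Within distance $\xi_0\sqrt t$ of the tips, $P>0$ on $I(t)$ and $[u^2]<0$ outside $I(t)$. Take $\delta A_*<\xi_0$, and let a star denote the self-similar solution.

Let $t_1\ge0$ be the largest time up to which $I=I^*$, and suppose that $t_1<1$. Define $t_2>t_1$ by $\sqrt{t_2}-\sqrt{t_1}=(1-\delta)(1-\sqrt{t_1})$. Then $I^*(t)\subset I(1)$ for $t\le t_2$. For $x\in I(1)$, let $\tau(x)$ be the time at which $x$ enters $I$. Fix $t\le t_2$.

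If $x\in I(t)\setminus I^*(t)$, then $x$ is within $\delta A_*\sqrt s$ of a tip for $\tau(x)\le s\le t$. So $\Pi(x,t)\ge0$. If $x\in I^*(t)\setminus I(t)$, then $x$ is within the same distance of a tip for $t\le s\le\tau(x)$. So
\[
h(x,t)=-\int_t^{\tau(x)}[u^2]\,ds\ge0.
\]
Since $\Pi^*\ge0$ and $h^*\ge0$, identity \eqref{compare} gives $\zeta=0$ on $(0,t_2]$. Both solutions are singular exactly at their tips, so $I=I^*$ up to time $t_2$. This contradicts the choice of $t_1$.
\end{proof}

We fix $\delta$ so that \eqref{lower} and Proposition \ref{rigid} hold.

\section{Existence of the solution after the splash}\label{s7}

\begin{proof}[Proof of Theorem \ref{main}]
\textbf{Step 1. A delayed problem.}
For small $\theta>0$, let $\cJ f(\alpha,t)$ be a smooth average of $f$ over times in $[(1-2\theta)t,(1-\theta)t]$ and over labels within distance $O(\theta\sqrt t)$ of $\alpha$. In each chart we use a convolution kernel that has vanishing first moments and is supported on the inner side. We patch the results by a partition of unity. Consider the system
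\begin{equation}\label{scheme}
\begin{gathered}
X=X_0+\int_0^t(1-\chi(s/2\theta))v\,ds,\\
Y=\cJ X,\qquad G=\cJ\big(\nabla X(\nabla X_0)^{-1}H_0\big),\qquad e=\cJ E^\sharp.
\end{gathered}
\end{equation}
Here $v$ and $E$ are those of the triple $(I,Y,G)$, and
\[
E^\sharp(t)=0\ \text{ for }t\le\theta,\qquad E^\sharp(t)=E(t)-\frac\theta tE(\theta)\ \text{ for }t>\theta .
\]
On $(0,\theta]$ this prescribes $Y=\cJ X_0$, $G=\cJ H_0$ and $e=0$. If the triple is known and admissible up to a time $T'$, then \eqref{scheme} defines a smooth triple up to the time $T'/(1-\theta)$. We show that it remains admissible on $(0,T]$, with $T$ independent of $\theta$.

Consider \eqref{adm} first. At unit scale, the derivatives of $\cJ X_0-X_0$ up to order two, and those of $\cJ H_0-H_0$ up to order one, are $O(\eps)$. The operator $\cJ$ is bounded on the H\"older spaces in Lemma \ref{flow}. This gives the H\"older bounds, and shows that $\Sigma(t)$ continues to increase.

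For the weighted $L^5$ bounds, use Minkowski's inequality where $d\ge C\theta$. Where $d\le C\theta$, use $|\nabla_{\alpha,t}\cJ f|\lesssim\theta^{-3/5}\|f\|_{C^{2/5}}$. Thus the left side of \eqref{adm} is at most $C\eps$, which is below $\eps^{3/4}$ for small $T$.

Next, the unit-scale $C^{1/12}$ norms of $e$ are at most $C_3$ times the supremum of those of $E$ up to time $T'$. We claim that, for $T$ and $\theta$ small, the latter are at most $\delta/C_3$.

Suppose not. Then there are $\theta_n\to0$ and $t_n\to0$ such that the scheme is admissible on $(0,t_n]$ and the bound fails at scale $t_n$. Apply Lemma \ref{blow}, and assume that $\theta_n/t_n\to\tau\in[0,\infty]$. By \eqref{lower}, $E_n\to E$ in $C^{1/12}$, locally on $(0,1]$.

On $(0,\min\{\tau,1\}]$ the limit has $e=0$. So it is self-similar there, and $E=0$ there. The correction term in $E_n^\sharp$ therefore disappears in the limit if $\tau>0$. It also disappears if $\tau=0$, because $E_n$ is bounded. Hence $e=E$ on $(0,1]$, and Proposition \ref{rigid} gives $E=0$. This contradicts $\|E_n\|_{C^{1/12}[\frac12,1]}>\delta/C_3$.

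So \eqref{scheme} has an admissible solution on $(0,T]$ for every small $\theta$.

\textbf{Step 2. Removing the delay.}
Let $\theta\to0$. The compactness argument of Lemma \ref{blow} applies without rescaling. We obtain an admissible triple and a solution of \eqref{lin} satisfying all the estimates of Sections \ref{s4} and \ref{s5}, with
\[
Y=X=X_0+\int_0^tv\,ds,\qquad G=\nabla X(\nabla X_0)^{-1}H_0,\qquad e=E .
\]
At this point $v=u\circ\hY$, and we must show that $\hY=X$.

The two labels of a tip have the same velocity $v$, so $b_+=b_-$. By Lemma \ref{abel}, \eqref{tangent} holds. Thus $X'(\alpha_+(t),t)$ and $X'(\alpha_-(t),t)$ are parallel. The vector
\[
\Delta(t)=X(\alpha_+(t),t)-X(\alpha_-(t),t)
\]
has zero first component. Its derivative $\dot\alpha_+X'(\alpha_+,t)-\dot\alpha_-X'(\alpha_-,t)$ is parallel to $X'$, whose first component is nonzero. So $\dot\Delta=0$, and $\Delta=0$ because $\Delta(0+)=0$. The same holds at the left tip.

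Hence the two particles that are at a tip at time $\tau$ are at the same point at that time. Afterwards both belong to $\Sigma(t)$, and their velocities are the values of $u$ on the seam at their abscissae. Let $\gamma$ be the difference of these abscissae. By \eqref{E1}, at unit scale,
\[
|\dot\gamma|\lesssim|\gamma|\,\big(r(\alpha_+(\tau),t)^{-1/2}+r(\alpha_-(\tau),t)^{-1/2}\big).
\]
The coefficient is integrable by \eqref{transv}, so $\gamma=0$. The two particles therefore have equal velocities and stay together. Every label of $\Sigma(t)$ other than $P_\pm$ has been a tip label. Thus $h=0$ on $I(t)$, and Lemma \ref{glue} gives $\hY=X$.

Now $b=u$. Since $\dive u=0$, we have $\det\nabla X=\det\nabla X_0$ and $\rho=1$. So \eqref{lin} is the momentum equation in (2), and $H$ is given by Cauchy's formula. It is divergence free in each sheet, and by (S2) it is tangent to the seam from both sides. Hence $\dive H=0$ across the seam. The bound $|\nabla X-\nabla X_0|\lesssim\sqrt t$ from Lemma \ref{flow} gives (4).

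In the original variables, $\|\partial_tv\|_2\lesssim t^{-1/2}$, $\|\nabla u\|_2\lesssim1$ and $\partial_tG=(H\cdot\nabla u)\circ X$. Testing the momentum equation with $u$ and this last equation with $H$ gives the energy equality.

\textbf{Step 3. The limit $t\to0$.}
Apply Lemma \ref{blow} to the solution just constructed, along any sequence $t_n\to0$. Every limit satisfies $e=E$, so it is the self-similar solution. This proves the convergence statements in (3). The bound for $\nabla u$ is \eqref{E1}. It is attained by \eqref{E3} and \eqref{lower}.

\textbf{Step 4. The sheets do not overlap.}
Since $|X-X_0|\lesssim t$, we have $h(x,t)\ge\kappa x^2/4-Ct$ in a fixed neighborhood of the origin. This is positive for $|x|\ge L\sqrt t$, where $L\ge A_*+2$ is a large constant.

For $|x|\le L\sqrt t$, follow a particle of the upper face. The kinematic conditions on the two faces give, at unit scale,
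\[
(\partial_t+\eps u_+^1\partial_x)h=\eps\big([u^2]-[u^1]\,\partial_x\eta_-\big).
\]
Let $\xi$ be the horizontal distance to the nearest tip. Then $|[u^1]\,\partial_x\eta_-|\lesssim\eps\sqrt\xi$. For small $T$ we also have $-[u^2]\approx\sqrt\xi$ on $|x|\le L+1$. Near the tips this follows from \eqref{E3} and \eqref{lower}. Elsewhere it follows from Step 3 and the positivity of $U$.

The particle reaches a tip after a time comparable to $\xi$, and $h=0$ there. Decreasing $T$ once more, we may assume that this happens within the interval of existence. Integrating backward from that time gives $h\approx\eps\xi^{3/2}$ at unit scale. In the original variables this reads $h\approx t^{1/4}\xi^{3/2}$.

So $h>0$ outside $I(t)$. Away from $P_\pm$, the map $X(\cdot,t)$ is injective because it is $C^1$-close to $X_0$. The glued surface is therefore the planar domain $\operatorname{int}X(M,t)$, and (1) follows.
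\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The Lagrangian map, velocity and magnetic field of the two solutions match in $L^2$ at $t=0$. Hence the weak formulations and the energy equalities add up. The statements about the topology follow from (1).

For the last statement, take two unit discs centered at $z_\pm(t)=(0,\pm(1-Vt/2))$, $t<0$. In them, with $z=(x,y)$, put
\[
u=(0,\mp V/2),\qquad H=(z-z_\pm)^\perp,\qquad p=\tfrac12(1-|z-z_\pm|^2).
\]
This is a smooth solution of \eqref{mhd}. It ends in a nondegenerate splash with $\kappa=2$ and $H_0(P_\pm)=(\pm1,0)$. By (4), $H$ jumps across $S(t)$ for small $t>0$.
\end{proof}

\appendix
\section{Further estimates and key lemmas}

The first two lemmas are classical.

\begin{lemma}\label{local}
Let $B$ be the unit disc or half-disc. Let $\mathcal X$ be $W^{1,5}$ or, in the case of the disc, the space of functions that are $C^{2/5}$ on each half. Let $\Psi$ be bi-Lipschitz with $\nabla\Psi\in\mathcal X$. Suppose that $(u,p)\in H^1\times L^2$ solves
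\[
\dive(\TT(u,p)+\Gamma)=F,\qquad\dive u=g\qquad\text{in }\Psi(B),
\]
and that $(\TT(u,p)+\Gamma)n=0$ on the image of the flat side, if there is one. Then, after pulling back by $\Psi$,
\[
\|(\nabla u,p)\|_{\mathcal X(B/2)}\le C\big(\|(\nabla u,p)\|_2+\|F\|_5+\|(\Gamma,g)\|_{\mathcal X}\big).
\]
In the disc, $p$ may be dropped from the right side once its mean has been subtracted. If only $F\in L^2$ and $\Gamma,g\in L^\infty$, one still has $(\nabla u,p)\in L^5(B/2)$.
\end{lemma}

These are the $L^q$ and Schauder estimates for the Stokes system \cite{ADN,GM}. In the piecewise case, freeze $\nabla\Psi$ on each side of the diameter. After a piecewise linear change of variables, the parts of the solution that are even and odd under reflection solve half-plane problems satisfying the complementing condition. The usual perturbation argument then applies.

\begin{lemma}\label{corner}
Let $B$ be the unit disc slit along the positive $x$-axis, $r=|(x,y)|$, and $\mu\in\{2/5,4/5\}$. Suppose that $(u,p)\in H^1(B)\times L^2(B)$, $\dive u=g$, and
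\[
\int\TT(u,p):\nabla\varphi=\int\Gamma:\nabla\varphi+f\cdot\varphi
\]
for all $\varphi\in H^1(B)$ vanishing near the circle. Then $(u,p)=(u(0)+S_k,p_k)+(u^\flat,p^\flat)$, where
\[
|k|+\|r^{-\mu}(\nabla u^\flat,p^\flat)\|_{L^2(B/2)}\le C\big(\|(\nabla u,p)\|_2+\|r^{-\mu}(\Gamma,g)\|_2+\|f\|_2\big),
\]
and $k=0$ if $\mu=2/5$. Here $(S_k,p_k)$, $k\in\R^2$, is the traction-free Stokes flow with velocity homogeneous of degree $\frac12$ and $S_k=\pm\frac12k\sqrt x$ on the faces $y=0^\pm$. On the negative axis it has $\TT_{22}=\frac12k^2|x|^{-1/2}$.
\end{lemma}

This is Kondrat'ev's theorem \cite{Kon,MR}. The exponents of the traction problem in the angle $2\pi$ are the multiples of $\frac12$.

The last lemma gives a right inverse of the divergence that acts on two spaces at once. Such operators are used for the unsteady Stokes system in \cite{MW}.

\begin{lemma}\label{Bog}
At unit scale there is a linear map $\mathsf B:L^2(\Omega(t))\to H^1(\Omega(t))$ with
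\[
\dive\mathsf Bg=g,\qquad\|\nabla\mathsf Bg\|_2\lesssim\|g\|_2,\qquad\|\mathsf B\dive R\|_2\lesssim\|R\|_2 .
\]
In particular, $\mathsf B\dive$ extends to a bounded operator on $L^2$.
\end{lemma}

\begin{proof}
Cover $\Omega(t)$, with bounded overlap, by connected pieces $\Omega_j$ whose diameter $\lambda_j$ is comparable to their distance from the tips. Use slit annuli near the tips, half-annuli in each sheet at intermediate distances, and boundedly many pieces at the scales $1$ and $1/\eps$. After dilation these pieces are uniformly Lipschitz immersed domains. Each contains an arc of $\partial\Omega(t)$ of length comparable to $\lambda_j$. Take a subordinate partition of unity with $|\nabla\chi_j|\lesssim\lambda_j^{-1}$.

Extend $\chi_jg$ across $\partial\Omega(t)$ into a collar by odd reflection in graph coordinates. Add a multiple of a bump function in the collar to make the mean zero. Both operations are bounded on $L^2$ and on $H^{-1}$. Now apply the Bogovski\u\i\ operator of the enlarged piece. On compactly supported data it maps $L^2$ to $H^1_0$ and $H^{-1}$ to $L^2$ \cite{CM}. Restrict the result to $\Omega(t)$ and sum over $j$.

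The gradient bound follows from the bounded overlap. If $g=\dive R$, then $\chi_jg=\dive(\chi_jR)-\nabla\chi_j\cdot R$. By Poincar\'e's inequality its $H^{-1}(\Omega_j)$ norm is $O(\|R\|_{L^2(\Omega_j)})$. This gives the last bound.
\end{proof}

\end{document}
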